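\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\cont}{cont}

\begin{document}
\title{On degree growth of polynomial automorphisms of $\C^3$ and $\C^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{polynomial automorphism, degree growth, dynamical degree, Poisson
bracket, Seshadri constant}
\subjclass[2020]{14R10, 37F80}

\begin{abstract}
We prove that the degrees of the iterates of a polynomial automorphism of
$\C^3$ or $\C^4$ are bounded, grow linearly, or grow exponentially. Hence five
is the least dimension in which quadratic growth occurs. The best previous
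bounds for subexponential growth were $O(n^4)$ on $\C^3$ and $O(n^6)$ on $\C^4$.

One half of the proof holds in every dimension: if an automorphism $f$ of $\C^d$
is a tower of fibrewise linear maps, then
$\deg f^n=O(n^{\lfloor (d-1)/2\rfloor})$, and this exponent is optimal.
\end{abstract}
\maketitle

\section{Introduction}

The degree of a polynomial automorphism $f=(f_1,\dots,f_d)$ of $\C^d$ is
$\deg f=\max_i\deg f_i$. The sequence $\deg f^n$ is submultiplicative, so the
dynamical degree
\[
\lambda(f)=\lim_{n\to\infty}(\deg f^n)^{1/n}
\]
exists, and $\deg f^n\ge\lambda(f)^n$ for all $n$.

For $d=2$ the sequence is bounded or grows exponentially \cite{FM}. For $d=3$
linear growth also occurs: in \cite{KZ} it was shown that Nagata's automorphism,
composed with a transposition, has wild iterates of multidegree
$(4n-3,4n-1,4n+1)$. Later D\'eserti \cite{De} and Urech \cite{Ur} constructed
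automorphisms of $\C^d$ with $\deg f^n$ of order $n^k$, for every integer
$0\le k\le(d-1)/2$. To describe the possible types of growth for $d\ge3$ is
Problem~8 of \cite{List}. Urech \cite{Ur} proved that an unbounded sequence
$\deg f^n$ has $O(m^d)$ terms smaller than $m$. Recently Hu \cite{Hu} proved that
$\lambda(f)=1$ implies $\deg f^n=O(n^{2d-2})$, for all dominant rational maps.

We show that the exponent of D\'eserti and Urech is optimal, in every dimension,
among towers of fibrewise linear maps (Theorem \ref{tower} below). We then use
this to solve the problem for $d=3$ and $d=4$.

\begin{theorem}\label{main}
Let $f$ be a polynomial automorphism of $\C^3$ or $\C^4$. Exactly one of the
following holds:
\begin{enumerate}
\item the sequence $\deg f^n$ is bounded;
\item there are $c,C>0$ such that $cn\le\deg f^n\le Cn$ for all $n\ge1$;
\item $\lambda(f)>1$.
\end{enumerate}
\end{theorem}

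For $d\ge5$ we do not prove that every automorphism with $\lambda(f)=1$ is such a
tower, so there our bound is restricted to towers.

Theorem \ref{main} cannot follow from estimates for birational maps, or for
automorphisms of general affine varieties. Growth of order $n^4$ occurs on
$\PP^3$ (see \cite{Ur}), and $(x,xy,yz)$ has quadratic growth on $(\C^*)^3$. The
special properties of $\C^d$ that we use are unique factorization and the
inequalities
\[
2\le\deg[g_1,g_2]\le\deg g_1+\deg g_2
\]
for the Poisson bracket of algebraically independent polynomials, familiar from
\cite{SU,KZ}. We apply them on double covers of $\C^d$ (Lemma \ref{wedge}).

\section{Automorphisms of $\C^d$ that are towers of fibrewise linear maps}

Put $B=\C[x_1,\dots,x_d]$, $E=\C(x_1,\dots,x_d)$ and $\sigma g=g\circ f$. A field
$\C\subset K\subset E$ is \emph{stable} if it is algebraically closed in $E$ and
$\sigma^NK=K$ for some $N\ge1$. An extension $K\subsetneq F$ of stable fields is a
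\emph{linear step} if there is a finite-dimensional $K$-subspace $V\subset F$ such
that $1\in V$, the field $F$ is algebraic over $K(V)$, and
\[
c\cdot\sigma^NV=V\qquad\text{for some }c\in F^*,\ N\ge1 .
\]
A \emph{tower field} is a field reached from $\C$ by finitely many linear steps.
We call $f$ a \emph{tower of fibrewise linear maps} if $E$ is a tower field.

\begin{theorem}\label{tower}
If an automorphism $f$ of $\C^d$ is a tower of fibrewise linear maps, then
$\deg f^n=O(n^{\lfloor(d-1)/2\rfloor})$.
\end{theorem}

The examples in \cite{De} are towers. They are built by repeatedly adjoining two
variables with $(x,y)\mapsto(y+px,x)$, where $p$ depends on the earlier
variables. Thus the exponent is optimal.

Replacing $f$ by an iterate changes neither these notions nor the statements to
be proved, and we do so freely. In particular we usually take $N=1$. A model of
$F/K$ is a normal projective $K$-variety with function field $F$. When $\sigma$
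acts on such a model, it acts semilinearly over $K$, like the twisted maps of
\cite{AX}.

For coprime $P,Q\in B$ put
\[
\deg(P/Q)=\deg P-\deg Q,\qquad h(P/Q)=\max(\deg P,\deg Q).
\]
A \emph{prime} is a prime ideal of height one, identified in $B$ with its
generator. It is \emph{horizontal} over $K$ if its valuation is trivial on $K$,
and \emph{vertical} otherwise. We call $K$ \emph{factorial} if it contains all
primes vertical over it. In that case $K$ is the fraction field of $K\cap B$, and
the ring $KB$ is the localization of $B$ obtained by inverting these primes.
Finally, put
\[
K_j=\{g\in E: h(\sigma^ng)=O(n^j)\},\qquad j\ge0 .
\]
We collect some elementary or standard facts.

\begin{enumerate}
\item[(a)] Since $\sigma$ preserves coprimality, $K_j$ is a factorial field. By the
rational root test it is algebraically closed in $E$, hence stable. The field
$K_0$ contains all periodic elements and all periodic primes. By L\"uroth's
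theorem it contains every stable field of transcendence degree one. It is
generated by a finite-dimensional $\sigma$-invariant subspace of $B$, so it is a
tower field.

\item[(b)] Let $K\subset F$ be a linear step, $y$ a basis of $V$ written as a column,
and $c\,\sigma y=My$. Then $\sigma^ny$ is proportional to $M_ny$, where
\[
M_n=\sigma^{n-1}(M)\cdots\sigma(M)M .
\]
Clearing denominators in $M$, we see that $K\subset K_j$ implies
$F\subset K_{j+1}$, and $K=\C$ implies $F\subset K_0$. If $G\supset K$ is stable and
does not contain $F$, then the algebraic closure of $GF$ in $E$ is a linear step
over $G$. Hence every stable field contains a largest tower field.

\item[(c)] Let $K\subset F$ be algebraically closed in $E$, and let $Y$ be a model of
$F/K$. With finitely many exceptions on both sides, the rule
$\ord_\p|_F=\ord_Z$ is a bijection between the prime divisors $Z$ of $Y$ and the
primes $\p$ that are horizontal over $K$ and vertical over $F$. Indeed, the map
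defined by $F\subset E$ is flat with geometrically integral fibres on a dense open
set. The same holds for any normal affine domain in place of $B$.

\item[(d)] If $S$ is a polarized model of a subfield $G$ over $\C$, then for $g\in G$
the number $h(g)$ and the degree of the polar divisor of $g$ on $S$ bound each
other up to constant factors. For a divisorial valuation $v$ of $E$ we have
$|v(g)|\le C_vh(g)$. Both statements follow by comparing intersection numbers on
a fixed model of $E$.
\end{enumerate}

The proof of Theorem \ref{tower} needs four lemmas.

\begin{lemma}\label{unit}
Assume $\lambda(f)=1$. If a stable field $G$ is not factorial, then there is a
product $u\notin G$ of integer powers of primes vertical over $G$ such that
$\sigma^Nu\in Gu$ for some $N\ge1$.
\end{lemma}

\begin{proof}
Let $U$ be the group generated by $G^*$ and the vertical primes. By (c), the
divisors of its elements on a model of $E/G$ are supported on a fixed finite set.
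So $U/G^*$ is a nonzero lattice, embedded in some $\mathbb Z^m$ by divisorial
valuations. By (d), the orbits of $\sigma$ in this lattice grow subexponentially.
By Kronecker's theorem the eigenvalues are roots of unity, so there is a nonzero
periodic vector.
\end{proof}

\begin{lemma}\label{models}
Let $K_0\subset K\subset F$ be stable fields.
\begin{enumerate}
\item Suppose $\trdeg_KF=1$, and let $R$ be the set of places of $F/K$ not induced by
any prime of $B$. If $R\ne\emptyset$, then $F/K$ has genus zero and $R$ has total
degree at most two.
\item If $K\subset F$ is a linear step, then $F/K$ has a smooth, geometrically
unirational model on which $\sigma$ acts and preserves an ample class.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\sigma$ acts on a model $Y\subset\PP^r_K$, embedded by a complete
invariant linear system, and preserves a closed subset $R$. Together with the
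generic point of $Y$, these define an $F$-point $\xi$ of
$\mathrm{Hilb}(\PP^r_\C)^2\times\PP^r_\C$, and $\sigma\xi\in\mathrm{PGL}_{r+1}(K)\xi$.
Consider the smallest closed $\mathrm{PGL}_{r+1}$-invariant subvariety over $\C$
containing $\xi$. By Rosenlicht's theorem \cite{Ro}, a dense invariant open subset
of it has a geometric quotient $\rho$, and this subset contains $\xi$. The point
$\rho(\xi)$ is fixed by $\sigma$, so it is defined over $K_0\subset K$. Thus
$y\mapsto\rho(Y,R,y)$ is constant on a dense open subset of $Y_{\overline K}$. This
means that the linear algebraic group preserving $(Y,R)_{\overline K}$ has a dense
orbit.

In (1) the set $R$ is invariant, and it is finite by (c). So it defines an
invariant ample class, and the curve has infinitely many automorphisms over
$\overline K$ preserving $R$. This proves (1).

In (2), let $Y$ be the normalization in $F$ of the image of the map given by $V$.
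The dense orbit makes it geometrically unirational. Its functorial resolution
\cite[Chapter 3]{Ko} is obtained by blowing up $\sigma$-invariant centres, so it
still has an invariant ample class.
\end{proof}

In the next two lemmas $D\in B$ is nonconstant and squarefree, and
$\sigma D\in\C^*D$. In particular $D\in K_0$. The ring $B'=B[\sqrt D]$ is normal. For
a field $K\ni D$ we write $K'=K(\sqrt D)$, and $g\mapsto\bar g$ is the conjugation
of $E'/E$. We fix extensions of $\sigma$ and of the valuation $-\deg$ to $E'$, and put
$h(a+b\sqrt D)=h(a)+h(b)$. A fixed rational expression in some elements of $E'$
and their derivatives increases $h+1$ by at most a constant factor. Also
$|\deg g|\le C(h(g)+1)$.

\begin{lemma}\label{wedge}
\begin{enumerate}
\item Let $\theta_1,\theta_2$ be forms $\sum g_i\,dx_i$ with $g_i\in E'$,
$\bar g_i=-g_i$ and $\deg g_i\le-1$. If $\theta_1\wedge\theta_2$ is regular along every
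prime of $B'$, then it is zero.
\item If $w\bar w=1$, then $dw/w$ is such a form.
\item If $\eta$ is a unit of $B'$ and $\eta\bar\eta=1$, then $|\deg\sigma^n\eta|$ is
bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The product is invariant under conjugation, so it is a rational $2$-form on
$\C^d$. It has no poles. This is clear along unramified primes. Along a ramified
prime, with local coordinates $z,t_i$ and $\bar z=-z$, the invariant regular
$2$-forms are generated by $d(z^2)\wedge dt_i$ and $dt_i\wedge dt_l$. So the
coefficients of the product are polynomials of degree at most $-2$, and they
vanish.

(2) The valued field $E'$ embeds in $k((x_1^{-1/2}))$, where $k$ is a finite
extension of $\C(x_2/x_1,\dots,x_d/x_1)$. There each $\partial/\partial x_i$ lowers
the degree by at least one.

(3) We may assume $\eta\notin\C$. By (1) and (2), $\eta$ and $\sigma\eta$ are
algebraically dependent. Put $t=\eta+\eta^{-1}\in B$. The algebraic closure of
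$\C(t)$ in $E$ is then stable, so $t\in K_0$ by (a). Finally,
$|\deg\sigma^n\eta|\le\deg\sigma^nt$.
\end{proof}

\begin{lemma}\label{slow}
Let $K$ be a tower field with $K_0\subset K\subset K_j$, and let $Z$ be a divisor of
$B'$ supported on primes vertical over $K'$. Then there are $m,N\ge1$ and
$c\in K'^*$ such that
\[
\dv c=m(\sigma^NZ-Z),\qquad
h\Bigl(\prod_{i=0}^{n-1}\sigma^{iN}c\Bigr)=O(n^j).
\]
\end{lemma}

\begin{proof}
Call a divisor \emph{slow} if it satisfies the conclusion. Slow divisors form a
group that contains the periodic primes, and a divisor with a slow nonzero
multiple is slow.

Join $K_0$ to $K$ by linear steps and adjoin $\sqrt D$. We get fields
\[
\C=G_0\subset G_1=K_0'\subset\dots\subset G_l=K',
\]
all algebraically closed in $E'$. Each $G_i/G_{i-1}$ has a smooth model $Y$ on which
an iterate of $\sigma$ acts, and acts trivially on $\Pic Y$. Indeed, for $i=1$ use
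(a) and functorial resolution: an iterate lies in a connected linear algebraic
group acting on $Y$. For $i>1$ take the base change of the model from Lemma
\ref{models}(2). Then $\Pic Y$ is a lattice on which numerical equivalence is
trivial, and $\sigma$ has finite order on it by the Hodge index theorem.

We prove by induction on $i$ that all primes vertical over $G_i$ are slow. There
are none for $i=0$. For the inductive step, horizontal and vertical will refer to
$G=G_{i-1}$. Let $\p$ be a nonperiodic horizontal prime whose valuation is
nontrivial on $G_i$. The primes at which the correspondence (c) fails for $Y$ form
a finite invariant set, so they are periodic. Thus $\p$ corresponds to a
nonperiodic prime divisor $P$ of $Y$. Choose $c_0\in G_i$ with divisor $\sigma P-P$ on
$Y$, and a basis $y=(y_1,\dots,y_r)$ of $H^0(Y,P)\subset G_i$. Then
\begin{equation}\label{rel}
c_0\,\sigma y=My,\qquad M\in\mathrm{GL}_r(G).
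\end{equation}

Choose commuting derivations $\partial_1,\partial_2,\dots$ of $E'$ with common kernel
$G$. The vectors $\partial^\alpha y$ span $E'^r$. Run through the multi-indices in
graded lexicographic order, and keep $\alpha$ if $\partial^\alpha y$ is independent
of the preceding vectors. Differentiating a dependence shows that the set
$\{\alpha_1,\dots,\alpha_r\}$ so obtained is closed under decreasing an entry. Hence
the generalized Wronskian $W(z)=\det(\partial^{\alpha_a}z_b)$ satisfies $W(y)\ne0$ and
\[
W(gz)=g^rW(z),\qquad W(Az)=\det A\cdot W(z)
\qquad(g\in E',\ A\in\mathrm{GL}_r(G)).
\]

For a prime $\q$ of $B'$ put
\[
\theta_\q(y)=
\begin{cases}
r\min_a\ord_\q y_a&\text{if $\q$ is horizontal,}\\[2pt]
\displaystyle\max_{A\in\mathrm{GL}_r(G)}\Bigl(\sum_a\ord_\q(Ay)_a-\ord_\q\det A\Bigr)
&\text{if $\q$ is vertical.}
\end{cases}
\]
The maximum exists, because $\ord_\q W(z)\ge\sum_a\ord_\q z_a-C_\q$ for a constant
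$C_\q$. For almost all vertical $\q$ we can take $C_\q=0$: a derivation that is
regular at $\q$, and kills an element of nonzero order, does not decrease
$\ord_\q$. It follows that $\theta_\q(y)=0$ for almost all $\q$. So
$\Theta(y)=\sum\theta_\q(y)\,\q$ is a divisor. By definition,
\[
\Theta(gy)=\Theta(y)+r\dv g,\quad \Theta(Ay)=\Theta(y)+\dv\det A,\quad
\Theta(\sigma y)=\sigma\Theta(y).
\]
Put $c=c_0^{-r}\det M$. Applying $\Theta$ to \eqref{rel}, and $W$ to its $n$-th
iterate, we get
\[
\dv c=\sigma\Theta(y)-\Theta(y),\qquad
\prod_{a=0}^{n-1}\sigma^ac=\frac{W(\sigma^ny)}{W(y)} .
\]
Since $h(\sigma^ny_a)=O(n^j)$, the divisor $\Theta(y)$ is slow. Its vertical part is
slow by induction. As $1,c_0\in H^0(Y,P)$, its horizontal part is $-r\p$ plus a
combination of periodic primes. Therefore $\p$ is slow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tower}]
By (b), $\lambda(f)=1$. Let $T_j$ be the largest tower field in $K_j$. It is
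factorial, since otherwise Lemma \ref{unit} would give a linear step inside $K_j$,
with $V=T_j+T_ju$. By (a) and (b), $T_0=K_0\ne\C$, and $T_{j+1}\ne T_j$ as long as
$T_j\ne E$. We claim that
\begin{equation}\label{claim}
\trdeg_{T_j}T_{j+1}=1\quad\Longrightarrow\quad j=0\ \text{ and }\ \trdeg_\C T_0\ge2 .
\end{equation}
Granting this, let $k$ be the least index with $T_k=E$. Then $d\ge2k+1$ and $E=K_k$,
which is the theorem.

Suppose that \eqref{claim} fails, and put $K=T_j$, $F=T_{j+1}$. It is enough to find
an element of $K_j$ in $F\setminus K$, for then $F\subset K_j$, against the maximality
of $T_j$. The set $R$ of Lemma \ref{models}(1) contains the poles of any polynomial
in $F\setminus K$, so it is nonempty and $F/K$ has genus zero. It does not consist
of two rational places: a function whose divisor is their difference would involve
only vertical primes, and so would lie in $K$. Thus $R$ is a single place, of degree
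one or two. Functions in $F$ without poles outside $R$ lie in $KB$.

\emph{Degree one.} Here $F=K(y)$ with $y\in B$ and $\sigma y=ay+b$, where $a,b\in K$.
For a nonzero rational form $\omega$, let $\cont\omega\in E^*$ be the greatest common
divisor of its coefficients. Since $f$ is an automorphism, $\cont$ commutes with
$\sigma$ up to constants. Let $\omega$ be the wedge of the differentials of a
transcendence basis of $K$, and put
\[
q=\cont(\omega\wedge dy)/\cont\omega .
\]
If $\sigma\omega=J\omega$, then $\sigma(\omega\wedge dy)=Ja\,\omega\wedge dy$. Hence
$\sigma q\in\C^*aq$. The horizontal primes occurring in $q$ are therefore periodic,
so there are none by (a), and $q\in K$. For $z=y/q$ we have $\sigma z=\gamma z+b'$ with
$\gamma\in\C^*$ and $b'\in K$. Thus
\[
\deg\sigma^ny\le\deg\sigma^nq+\max\bigl(\deg z,\max_{i<n}\deg\sigma^ib'\bigr)=O(n^j),
\]
and $y\in K_j$, a contradiction.

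\emph{Degree two.} Since $K$ is factorial, the residue field of $R$ is
$K'=K(\sqrt D)$ with $D\in K\cap B$ nonconstant and squarefree. It is preserved by
$\sigma$, so $\sigma D\in\C^*D$. Write $F'=K'(u)$, where the zero and the pole of $u$
are the two places above $R$. Then $u\bar u\in K^*$ and, after passing to $\sigma^2$,
$\sigma u\in K'u$. Put
\[
w=u/\bar u,\qquad b=\sigma w/w\in K' .
\]
Both have norm one, and $\dv w$ is vertical over $K'$. It suffices to prove
\begin{equation}\label{w}
|\deg\sigma^nw|=O(n^j).
\end{equation}
Indeed, $u^2=w\cdot u\bar u$ then gives the same bound for $u$ and $\bar u$. So a
multiple of $u+\bar u\in KB$ by an element of $K^*$ is a polynomial in $K_j$, and it
lies in $F\setminus K$.

Assume $j\ge1$, and apply Lemma \ref{slow} to $Z=\dv w$. After passing to an
iterate, $b^m/c$ is a unit of $B'$. So $\eta=b^{2m}\bar c/c$ is a unit of norm one, and
\[
(\sigma^nw/w)^{2m}=\prod_{i<n}\sigma^i\eta\cdot\prod_{i<n}\sigma^i(c/\bar c).
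\]
The first product has degree $O(n)$ by Lemma \ref{wedge}(3), and the second has
degree $O(n^j)$. This gives \eqref{w}.

Finally, assume $j=0$ and $\trdeg_\C K=1$. By the polynomial form of L\"uroth's
theorem, $K\cap B=\C[t]$, and so $D=\delta(t)$. If $\delta$ has degree one, then
$K'=\C(\sqrt D)$, and $\deg$ is invariant under conjugation on $K'$. Thus
$\deg\sigma^ib=0$ for all $i$, which gives \eqref{w}. If $\delta$ has degree at least
two, then $\theta_1=dt/\sqrt D$ and $\theta_2=dw/w$ satisfy the conditions on
coefficients in Lemma \ref{wedge}(1). The form $\theta_1$ is regular on the smooth
curve $\operatorname{Spec}\C[t,\sqrt D]$. Each pole of $\theta_2$ lies over a point of this
curve, with local parameter $\pi$, and $\pi\cdot\frac{d\pi}\pi\wedge\frac{dw}w$ is
regular along it. Hence $\theta_1\wedge\theta_2$ is regular, and so zero. Then $w$ is
algebraic over $K$, which is false.
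\end{proof}

\section{Proof of the theorem}

For stable fields $K\subset F$, with $K$ factorial and fixed, put $A(F)=F\cap KB$. The
following lemma produces linear steps. Its second and third steps adapt the
differentiation method of \cite{EKL}, and its use in \cite{HK,AI} to obtain
fibrations from small Seshadri constants.

\begin{lemma}\label{minimal}
Assume $\lambda(f)=1$. Let $K\subsetneq F$ be stable fields with no stable field
strictly between them. If $K$ is factorial and $A(F)\ne K$, then $K\subset F$ is a
linear step.
\end{lemma}

\begin{proof}
The ring $A(F)$ is integrally closed in $E$, so its fraction field is stable and
equals $F$. Choose $y_1,\dots,y_l\in B$ generating $F$ over $K$. Put
\[
e=\trdeg_KF,\qquad a=2e+3,\qquad N=\binom{ea+e}{e},
\]
and fix a rational $s\in(0,1)$ with $s^{-(N+e+1)}<2$. For a normalized divisorial
valuation $v$ of $F/K$ let
\[
\varphi_n(v)=\max\bigl(0,\ \max_{0\le i\le n,\ 1\le b\le l}-s^iv(\sigma^iy_b)\bigr).
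\]
For $t>0$ let $V_{n,t}$ be the $K$-space of all $\omega\in(\Omega^e_{F/K})^{\otimes2}$
such that, for every $v$,
\[
\ord_v\omega\ge0\ \text{ if }\varphi_n(v)=0,\qquad
\ord_v\omega\ge-2-t\varphi_n(v)\ \text{ if }\varphi_n(v)>0 .
\]
These spaces increase with $n$ and $t$. Put $V_t=\bigcup_nV_{n,t}$. From
$\varphi_n(v\circ\sigma)\le\varphi_{n+1}(v)/s$ we get
\begin{equation}\label{shift}
\sigma V_t\subset V_{t/s}.
\end{equation}
We have $-v(P)\le C_v\deg P$ for $P\in B\cap F$, so $\sup_n\varphi_n(v)<\infty$ because
$\lambda(f)=1$. By (c), this supremum is zero for almost all prime divisors of a
fixed model. Hence $\dim V_t<\infty$, and $V_t=V_{n,t}$ for large $n$.

Choose $m\ge1$ with $ms^i\in\mathbb Z$ for $i\le n$, and resolve the linear system
spanned by $1$ and the $(\sigma^iy_b)^{ms^i}$. On any sufficiently high log resolution
$X$ we obtain an effective, nef and big $\mathbb Q$-divisor $L$ with $\varphi_n(v)=v(L)$,
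whose support $\Delta$ has simple normal crossings. Logarithmic forms remain
logarithmic on higher models, so
\[
V_{n,t}=H^0(X,2K_X+2\Delta+\lfloor tL\rfloor).
\]
In particular $t_0=\inf\{t>0:\dim V_t\ge2\}$ is finite.

It suffices to find $t>t_0$ with $V_t=V_{t/s}$. Then $\sigma V_t=V_t$ by \eqref{shift},
and $V=V_t/\omega$, for any nonzero $\omega\in V_t$, defines a linear step over $K$
inside $F$. By minimality this step is $F$. If $t_0=0$, any small $t$ will do. So
assume $t_0>0$. Below, points and curves are taken over the uncountable field
$\overline K$. Given $t>t_0$, we choose $n$ and $X$ so that $V_t=V_{n,t}$ and the moving
part $H$ of $V_t$ is free.

\emph{Step 1. If $t_0<t<2t_0$, then through a general point $x$ there is an integral
curve $C$ with $H\cdot C<a\mult_xC$.}

Put $\Gamma=K_X+\Delta+\lceil tL/2\rceil$. Then $\Gamma\sim_{\mathbb Q}H/2+\Xi$ with $\Xi$
effective. Suppose that there is no such curve through some
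$x\notin\operatorname{Supp}\Xi$. Then the Seshadri constant of $H/2$ at $x$ exceeds $e+1$.
So on the blow-up $\beta$ of $x$, with exceptional divisor $\Sigma$, the class
$\beta^*H/2-(e+1)\Sigma$ is nef and big. Nadel's vanishing theorem
\cite[Section 9.4]{La} gives
\[
H^1\bigl(\mathcal O(\beta^*(K_X+\Gamma)-2\Sigma)\otimes\mathcal J(\beta^*\Xi)\bigr)=0 .
\]
The multiplier ideal is trivial near $\Sigma$, so $K_X+\Gamma$ generates $1$-jets at $x$.
But $K_X+\Gamma\le2K_X+2\Delta+\lfloor tL/2\rfloor$. Hence $\dim V_{t/2}\ge2$, contradicting
$t/2<t_0$.

Call an irreducible family of pointed integral curves $(C_\tau,y_\tau)$
\emph{$t$-small} if the points $y_\tau$ are dense and
$H\cdot C_\tau<a\mult_{y_\tau}C_\tau$ for general $\tau$. The number $H\cdot C_\tau$ is the
degree of the moving part of $V_t$ on the normalization of $C_\tau$. It does not
depend on the model, and it does not increase when $V_t$ is replaced by a nonzero
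subspace. Let $G_t$ be the field of all $g\in F$ that are constant on the general
curve of every $t$-small family. It is algebraically closed in $F$ and increases
with $t$. By \eqref{shift}, $\sigma G_t\subset G_{t/s}$.

\emph{Step 2. If $t_0<t<2t_0s^e$, then $G_t=K$.}

By Step 1 and the countability of the set of components of the Hilbert scheme,
small families exist for all parameters in $(t_0,2t_0)$. So the $e+1$ fields
$G_{ts^{-i}}$, $0\le i\le e$, have transcendence degree less than $e$ over $K$. Two
consecutive ones coincide. That field is stable, so it equals $K$.

\emph{Step 3. If $t_0<t<2t_0s^e$, then $\dim V_t\le N$.}

Otherwise, linear algebra over $\overline K(X)$ gives a nonzero family $\Phi(x,y)$ of
sections of $H$ in the variable $y$, with $x$ in an open set $U$ having \'etale
coordinates, such that $\Phi$ has multiplicity at least $ea$ along the diagonal of
$U\times X$. Let $Z\subsetneq U\times X$ be a closed irreducible set containing the
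diagonal, and suppose $\mu=\mult_Z\Phi\ge a$. We will find a closed irreducible
$Z^+\supsetneq Z$ with $\mult_{Z^+}\Phi>\mu-a$. After at most $e$ repetitions this
gives $\Phi=0$, a contradiction.

Take a $t$-small family, and a component of $\{(x,\tau):(x,y_\tau)\in Z\}$ that
dominates $Z$ and the parameter space. Let $Z^+\supset Z$ be the closure of the union
of the corresponding curves $\{x\}\times C_\tau$. A derivative of $\Phi$ in $x$, of order
at most $\mu-a$, is a family of sections of $H$ with multiplicity at least $a$ along
$Z$. By smallness it vanishes on these curves, hence on $Z^+$. As $Z^+$ dominates the
second factor, the multiplicity along it can be computed on a general slice
$U\times\{y\}$. Therefore $\mult_{Z^+}\Phi>\mu-a$.

Suppose that $Z^+=Z$ for all choices, and let $Z^y$ be the closure in $X$ of
$\{x:(x,y)\in Z\}$. For general $\tau$ and general $y\in C_\tau$ we have
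$Z^{y_\tau}\subset Z^y$. Both sets are equidimensional, of the same dimension and
degree, so they are equal. Thus the ratios of the Chow coordinates of $Z^y$ are
constant along all $t$-small families. The Galois group of $\overline K/K$ permutes
these families, so these ratios are algebraic over $G_t=K$, hence constant. Since
$y\in Z^y$, we get $Z=U\times X$, which was excluded. This proves Step 3.

The $N+1$ nested spaces $V_{t_0s^{-i}}$, $1\le i\le N+1$, now have dimensions between
$2$ and $N$. So two consecutive ones coincide.
\end{proof}

We use two more known results. By Zariski's theorem \cite{Za}, the intersection of
a normal affine $K$-domain with a field $F\supset K$ of transcendence degree at most
two over $K$ is a finitely generated $K$-algebra. By \cite[Theorem 0.2]{DF}, a
birational self-map of a complex projective surface with dynamical degree one
either has bounded degrees or preserves a fibration over a curve.

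\begin{theorem}\label{low}
If $d\le4$ and $\lambda(f)=1$, then $f$ is a tower of fibrewise linear maps.
\end{theorem}

\begin{proof}
Let $K$ be the largest tower field, and suppose $K\ne E$. It contains $K_0$, it is
factorial by Lemma \ref{unit}, and there is no linear step over it. Choose a
maximal stable field $G\supset K$ with $A(G)=K$. Lemma \ref{minimal}, applied to a
minimal stable extension of $K$, shows that $G\ne K$. As $G\cap B\subset K$, the field
$G$ is not factorial.

Take $u$ from Lemma \ref{unit}, and let $F$ be the algebraic closure of $G(u)$ in $E$.
The zeros and poles of $u$ on the curve $F/G$ belong to the set $R$ of Lemma
\ref{models}(1). So $R$ consists of two rational places on a curve of genus zero.
Changing $u$, we may assume
\[
F=G(u),\qquad R=\{0,\infty\},\qquad\sigma u\in Gu .
\]
Then $A(F)\subset G[u,u^{-1}]$.

We claim that $A(F)$ is a graded subring. Let $g=\sum g_iu^i\in A(F)$, and let
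$\p\notin K$ be a prime. If $\p$ is horizontal over $G$, then every nonzero $g_iu^i$
has order zero at $\p$. Now apply (c) to the model $S\times\PP^1$ of $F/\C$, where $S$ is
a model of $G/\C$. It shows that almost all primes vertical over $G$ satisfy
\[
\ord_\p\sum a_iu^i=\min_i\ord_\p(a_iu^i)\qquad\text{for all }a_i\in G .
\]
The exceptions form a finite invariant set, so they lie in $K_0\subset K$. Thus
$\ord_\p(g_iu^i)\ge0$ for every $\p\notin K$, which proves the claim.

So $A(F)=\bigoplus A_i$, where $\sigma A_i=A_i$ and $A_0=K$. By the maximality of $G$,
some $A_i$ with $i\ne0$ is nonzero. If $A(F)$ were finitely generated over $K$, then
$V=K+A_i$ would be finite-dimensional and would give a linear step over $K$. Hence
$F\ne E$, and $\trdeg_KF\ge3$ by Zariski's theorem. Since $d\le4$, this forces $K=\C$
and $\trdeg_\C G=2$. By (d), $\sigma$ induces on $G$ a birational surface map with
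dynamical degree one. Either $G\subset K_0$, or $G$ contains a stable field of
transcendence degree one. In both cases $K_0\ne\C$, contradicting $K_0\subset K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $\lambda(f)=1$ and that $\deg f^n$ is unbounded. Theorems \ref{low} and
\ref{tower} give $\deg f^n=O(n)$. For the lower bound we use the customary local
analysis of a linear difference equation.

As $E\ne K_0$ is a tower field, (b) gives a linear step over $K_0$. Rescale its space
$V$ so that it lies in the factorial ring $K_0B$ and has no common factor. The
multiplier $c$ is then a unit of $K_0B$, so $c\in K_0$ and $\sigma V=V$. Choose a basis
$y$ of $V$ in $B$, and write $\sigma^ny=M_ny$ as in (b). Applying the operators
$\partial^{\alpha_a}$ of a nonzero generalized Wronskian over $K_0$, and solving for
$M_n$, we see that the entries of $M_n$ satisfy $h=O(\deg f^n)$. Also, $h$ is unbounded
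on these entries, since otherwise all $y_i$ would lie in $K_0$.

By (a), $\sigma$ acts on a polarized model $S$ of $K_0/\C$ and preserves the
polarization. For a prime divisor $v$ of $S$, let $p_n(v)\ge0$ be the largest order of
a pole of an entry of $M_n$ along $v$. By (d), it suffices to show that
$\sum_vp_n(v)\deg v$ is either bounded or at least $cn-C$, with $c>0$. Only finitely
many orbits of divisors contribute, and we treat them separately. After passing to
an iterate, each of them is infinite or consists of one divisor.

Let $v_i=\sigma^iv_0$ be an infinite orbit. Choose $m$ such that $M^{\pm1}$ is regular
along $v_i$ for $|i|>m$. The numbers $p_n(v_i)$ are uniformly bounded, and they vanish
unless $-m\le i<n+m$. For $m\le i<n-m$ they all equal the order of the pole of
$\sigma^m(M)\cdots\sigma^{-m}(M)$ along $v_0$. So this orbit contributes $cn+O(1)$, with
$c\ge0$.

Now let $\sigma v=v$, and let $z$ be one of the $y_i$. Take the shortest relation
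$\sigma^mz=\sum_{i<m}a_i\sigma^iz$ over $K_0$. If all $\ord_va_i\ge0$, then the coordinates
of $\sigma^nz$ have poles of bounded order along $v$. Otherwise put
\[
\kappa=\max_i\frac{-\ord_va_i}{m-i}>0,\qquad
\Bigl\|\sum_{i<m}g_i\sigma^iz\Bigr\|=\max_i\,(i\kappa-\ord_vg_i).
\]
Then $\sigma$ increases $\|\cdot\|$ by at most $\kappa$, and $\|\sigma^mz\|=m\kappa$. So
$\sigma$ induces a semilinear operator of degree $\kappa$ on the associated graded
space, which has rank $m$, and the $m$-th power of this operator is nonzero. Hence it
is not nilpotent. The class of $z$ is a cyclic vector, so $\|\sigma^nz\|=n\kappa$ for all
$n$. Therefore $p_n(v)\ge n\kappa-C$.

In all cases the contribution of an orbit is bounded or at least linear. As the sum
is unbounded, $\deg f^n\ge cn$ for some $c>0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AX} M. Abboud, J. Xie, \emph{Dynamical degrees of twisted rational maps},
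arXiv:2608.09275.
\bibitem{AI} F. Ambro, A. Ito, \emph{Successive minima of line bundles}, Adv. Math.
365 (2020), 107045.
\bibitem{List} P. Berger, E. Bedford et al., \emph{H\'enon maps: a list of open
problems}, arXiv:2312.03907.
\bibitem{De} J. D\'eserti, \emph{Degree growth of polynomial automorphisms and
birational maps: some examples}, arXiv:1602.04642.
\bibitem{DF} J. Diller, C. Favre, \emph{Dynamics of bimeromorphic maps of surfaces},
Amer. J. Math. 123 (2001), 1135--1169.
\bibitem{EKL} L. Ein, O. K\"uchle, R. Lazarsfeld, \emph{Local positivity of ample line
bundles}, J. Differential Geom. 42 (1995), 193--219.
\bibitem{FM} S. Friedland, J. Milnor, \emph{Dynamical properties of plane polynomial
automorphisms}, Ergodic Theory Dynam. Systems 9 (1989), 67--99.
\bibitem{Hu} F. Hu, \emph{Degree growth of rational and meromorphic self-maps},
arXiv:2610.18094.
\bibitem{HK} J.-M. Hwang, J. Keum, \emph{Seshadri-exceptional foliations}, Math. Ann.
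325 (2003), 287--297.
\bibitem{KZ} M. Kara\'s, J. Zygad\l o, \emph{On multidegree of tame and wild
automorphisms of $\C^3$}, arXiv preprint, 2009.
\bibitem{Ko} J. Koll\'ar, \emph{Lectures on Resolution of Singularities}, Princeton
University Press, 2007.
\bibitem{La} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry II}, Springer, 2004.
\bibitem{Ro} M. Rosenlicht, \emph{A remark on quotient spaces}, An. Acad. Brasil.
Ci\^enc. 35 (1963), 487--489.
\bibitem{SU} I. Shestakov, U. Umirbaev, \emph{Poisson brackets and two-generated
subalgebras of rings of polynomials}, J. Amer. Math. Soc. 17 (2004), 181--196.
\bibitem{Ur} C. Urech, \emph{Remarks on the degree growth of birational
transformations}, arXiv:1606.04822.
\bibitem{Za} O. Zariski, \emph{Interpr\'etations alg\'ebrico-g\'eom\'etriques du
quatorzi\`eme probl\`eme de Hilbert}, Bull. Sci. Math. 78 (1954), 155--168.
\end{thebibliography}
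\end{document}
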